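# Breaking the $n^{1/3}$ Barrier for Directed Hopsets and Shortcut Sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** A $(\beta,\varepsilon)$-hopset of a weighted directed graph is a set of added edges that preserves distances and gives every reachable pair a $(1+\varepsilon)$-approximate shortest path with at most $\beta$ edges. A shortcut set is the analogous object for reachability. With $O(n)$ added edges, the best known hopbound has been $\tilde O(n^{1/3})$, due to Kogan and Parter for shortcut sets and to Bernstein and Wein for hopsets.

We show that the exponent $1/3$ is not optimal for either problem. There is an absolute constant $c>0$ such that, for fixed $\varepsilon$ and polynomially bounded weights, every directed graph has a hopset with $O(n)$ edges and hopbound $\tilde O(n^{1/(3+c)})$. We improve the entire size–hopbound tradeoff, using a deterministic greedy algorithm.

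The same analysis gives sparser approximate distance preservers, and exact hopsets of near-linear size with hopbound $n^{1/2-\Omega(1)}$ in unweighted graphs. The constant $c$ is very small, and a gap to the $n^{1/4}$ lower bound remains.

## 1 Introduction

Many algorithms for reachability and shortest paths are fast only when the relevant paths have few edges. Shortcut sets, which go back to Thorup [Tho92], and hopsets enforce this property by adding edges.

**Definition 1.1 (Shortcut Set).** A *$\beta$-shortcut set* of a directed graph $G$ is a subset $H$ of its transitive closure such that, whenever $u$ reaches $v$, the graph $G\cup H$ has a $uv$-path with at most $\beta$ edges.

**Definition 1.2 (Hopset).** A *$(\beta,\varepsilon)$-hopset* of a weighted directed graph $G$ is a set $H$ of weighted edges with two properties. First, $G\cup H$ has the same distances as $G$. Second, whenever $u$ reaches $v$, the graph $G\cup H$ has a $uv$-path with at most $\beta$ edges and length at most $(1+\varepsilon)\operatorname{dist}(u,v)$. The hopset is *exact* if $\varepsilon=0$.

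**Motivation.** In parallel, distributed and dynamic algorithms, the hopbound $\beta$ typically controls the depth of a search, while $|H|$ contributes to its work. The basic extremal question is how small $\beta$ can be when $|H|=O(n)$.

### 1.1 Previous work

Joining all pairs in a random vertex sample gives an exact hopset of size $\tilde O(n^2/\beta^2)$ [UY91]. Kogan and Parter [KP22a] reduced the size for shortcut sets to
$$\tilde O\big(n^2/\beta^3+(n/\beta)^{3/2}\big).\tag{1}$$
Bernstein and Wein [BW23] obtained (1) for $(\beta,\varepsilon)$-hopsets, with an overhead of $\varepsilon^{-2}\log^7 n\log^2(nW)$ for weights in $[1,W]$. Later work reached (1) for shortcut sets greedily, with a subpolynomial saving [BBB+25], and gave faster constructions [BDH+26]. None of it changed the exponents.

On the other side, a line of work begun by Hesse [Hes03] led to the lower bound $\beta=\tilde\Omega(n^{1/4})$ for linear-size shortcut sets, proved by Bodwin and Hoppenworth [BH23]. They also showed that sampling is nearly optimal for exact hopsets in weighted graphs. Hoppenworth, Xu and Xu [HXX25] showed the same for approximate hopsets with exponential weights, so some dependence on $W$ is necessary. They also proved a lower bound of $\Omega(n^{2/7})$ for exact hopsets in unweighted graphs.

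### 1.2 Our Contribution

**Theorem 1.1.** *There are absolute constants $c\in(0,1)$ and $C$ with the following property. Let $G$ be a directed graph with $n\ge4$ vertices and integer weights in $[1,W]$. Let $\varepsilon\in(0,1)$ and $(\log n/\varepsilon)^C\le\beta\le n/(\log n/\varepsilon)^C$. Then $G$ has a $(\beta,\varepsilon)$-hopset $H$ with*
$$|H|=\begin{cases}O\Big(\dfrac{n^2}{\beta^{3+c}}\log^2 n\,\log(nW)\Big)&\text{for }\beta\le n^{1/(3+c)},\\[3mm] O\Big(\big(\tfrac n\beta\big)^{\frac{3+c}{2+c}}\log^4 n\,\log(nW)\Big)&\text{for }\beta> n^{1/(3+c)}.\end{cases}$$

For the remaining values of $\beta$, the same bounds hold up to a factor $(\log n/\varepsilon)^{O(1)}$. For smaller $\beta$ take the transitive closure, and for larger $\beta$ take the hopset for the largest admissible value.

Theorem 1.1 improves on (1) by a polynomial factor whenever $\beta$ and $n/\beta$ are both polynomial in $n$. In particular, for fixed $\varepsilon$ and polynomial $W$, it gives hopbound $\tilde O(n^{1/(3+c)})$ with $O(n)$ edges. Unit weights give the same improvement for shortcut sets.

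The natural target is hopbound $n^{1/4+o(1)}$, which would match [BH23]. We neither prove nor refute that bound. The value of $c$ from our proof is extremely small, and we have not computed it.

**Construction Time.** The construction is deterministic and runs in polynomial time. We have not tried to make it fast.

**Applications.** Appendix A gives $(1+\varepsilon)$-approximate distance preservers with $n^{4/3-\Omega(1)}$ edges for $n$ demand pairs. Appendix B proves the following theorem. Together with [BH23], it separates weighted from unweighted exact hopsets.

**Theorem 1.2.** *Every unweighted graph, directed or undirected, has an exact hopset with $O(n\log^2 n)$ edges and hopbound $O(n^{3/(6+2c)})$.*

**Techniques.** The greedy framework comes from [BRR10, BBB+25]. Lemma 3.3 is an entropy form of the counting argument behind (1). Our new step is to show that this count cannot be nearly tight. Several ideas from other areas enter the proof:

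- Entropy across dyadic scales is used in the style of Hochman [Hoc14].
- The principle that independent families of curves force large dimension is familiar from [DR16]. Our version follows the multiscale Loomis–Whitney argument of Guth [Gut15].
- Lemma 3.6 uses Minty's parametrization of monotone sets [Min62].
- A density increment from convex position appears in the work of Pham and Zakharov on non-averaging sets [PZ24].

Apart from standard facts about entropy, the only result used as a black box is the testability of graph colorability [GGR98, AK02].

### 1.3 Notation

A path $\pi$ is simple, has $|\pi|$ hops, and has length $\operatorname{len}(\pi)$. Logarithms are to base 2. We write $\mathbf H$ for entropy and $\mathbf I$ for mutual information. Besides the chain rule and data processing, we use three consequences of the nonnegativity of relative entropy.

- **(I1)** If $\phi>0$ and $A'$ is an independent copy of $A$, then $\mathbb E\log\phi(A,B)\le \mathbf I(A;B)+\mathbb E_B\log\mathbb E_{A'}\phi(A',B)$.
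- **(I2)** An event with probability $p$ for $(A',B)$ has probability at most $(\mathbf I(A;B)+1)/\log(1/p)$ for $(A,B)$.
- **(I3)** If $\phi>0$, then $\mathbf H(A)+\mathbb E\log\phi(A)\le\log\sum_a\phi(a)$. In particular, an integer-valued $A$ has $\mathbf H(A)\le2+2\,\mathbb E\log(1+|A|)$.

## 2 Technical Overview

This section is informal, and the proofs do not rely on it.

**The Bottleneck of [KP22a, BW23].** Suppose we have many paths with $\beta$ hops, and no new edge would shorten more than one of them substantially. Fix two paths $P$ and $Q$. For every path that meets $P$ and later meets $Q$, record its positions on $P$ and on $Q$. These positions must increase together, because two nested crossings could share a shortcut. So $P$ and $Q$ are joined by $O(\beta)$ paths, and double counting gives the bound $n^2/\beta^3$. To improve it, we must rule out systems in which this count is almost tight.

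**General Strategy.** Fix $P$, and label each vertex by the position at which a path through that vertex left $P$. We call this function a *clock*. It is monotone along every path, and it is constant along the paths that come from $P$.

A monotone function is nearly linear at most scales. So we may sample several pairs, each consisting of a clock and a path along which it is constant, in a small neighborhood. We then form the matrix of slopes of every sampled clock along every sampled path. This matrix is nonnegative and has zero diagonal.

**Contribution 1: A Rank Dichotomy.** If the matrix has rank at least four, then four families of paths move in independent directions. The system is then at least four-dimensional. This is impossible at most scales, since near-tightness at linear size leaves only about $\beta^3$ vertices.

If the rank is at most three, the directions lie on a convex curve. They split into $O(K)$ classes, within which all slopes are at most $K^{-2}$. Passing to one class loses a factor $K$ in the number of paths, but it slows the clocks by a factor $K^2$. The counting bound therefore becomes tighter by a factor $K$. This cannot happen too often either.

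**Contribution 2: Zooming with Bounded Loss.** The gain $K$ is only a constant, so passing to a smaller neighborhood must not lose a logarithmic factor. We define neighborhoods by near-optimal rate–distortion codes for the clocks, which lose only $O(1)$ bits. We then choose a subsystem that nearly minimizes an entropy potential, and show that both cases of the dichotomy contradict its minimality.

**Remaining Details.** Paths may overlap, and the graph may have cycles and weights. Section 3.3 handles these issues by sampling and pruning. Their only trace in the main argument is a negligible error in the monotonicity of clocks.

## 3 Proof of Theorem 1.1

We first prove that for $\beta\ge(\log n/\varepsilon)^{C/3}$ there is a hopset of size
$$O\big((n+n^2/\beta^{3+c})\log^2n\,\log(nW)\big).\tag{2}$$
This gives the first case of the theorem. Section 3.5 deduces the second.

### 3.1 Hopset Construction

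**Definition 3.1 (Saving).** Fix a weighted directed graph $G'$ and parameters $D,\ell>0$ and $\xi\in(0,1)$. A *candidate edge* is a pair $e=(x,y)$ such that $x$ reaches $y$, with weight $\operatorname{dist}_{G'}(x,y)$. Its *saving* on a path $\pi$ is the largest integer $k\ge0$ for which $G'+e$ has a path with the endpoints of $\pi$, at most $|\pi|-k$ hops, and length at most $\operatorname{len}(\pi)+\xi Dk/\ell$.

**Lemma 3.1 (Good Edge Lemma).** *There are absolute constants $c\in(0,1)$ and $C_1$ with the following property. Let $G'$ have $n$ vertices, let $\ell\ge(2\log n/\xi)^{C_1}$, and put $S=\max\{n,\,n^2/\ell^{3+c}\}$. For every distribution on paths with between $\ell$ and $2\ell$ hops and length at most $2D$, some candidate edge has expected saving at least $\ell/S$.*

We may assume that $\beta$ is an integer. Set $\xi=\varepsilon/(4\log n)$ and $H=\emptyset$. For each power of two $D\le2nW$, do the following.

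1. For each pair $s,t$ with $D/2<\operatorname{dist}(s,t)\le D$, let $\pi_{st}$ be a shortest path.
2. Run one *phase* for each value $\ell=2^j\beta<n$ with $j\geq0$, in decreasing order. Call $\pi_{st}$ *active* if it has more than $\ell$ hops. While some path is active:
   - add to $H$ the candidate edge of $G\cup H$ with the largest total saving on the active paths;
   - replace each active path by a path witnessing its saving.

Savings can be computed in polynomial time by the hop-limited Bellman–Ford algorithm.

### 3.2 Proof of Theorem 1.1 using the Good Edge Lemma as a Black Box

**Hopbound Analysis.** Every path has at most $2\ell$ hops at the start of phase $\ell$, and at most $\ell$ at its end. The last phase has $\ell=\beta$.

**Distance Approximation Analysis.** The added edges preserve distances. The savings on one path in one phase sum to at most $2\ell$, so its length grows by at most $2\xi D$ in that phase. There are at most $\log n$ phases. The total growth is thus at most $\varepsilon D/2\le\varepsilon\operatorname{dist}(s,t)$. In particular, lengths never exceed $2D$.

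**Hopset Size Analysis.** Take $C=15C_1$, so that Lemma 3.1 applies in every phase. Apply it to a uniformly random active path. It shows that each iteration multiplies the total number of hops on active paths by at most $1-1/(2S)$. This total starts below $n^3$, so a phase adds $O(S\log n)$ edges. Summing over all phases and all $D$ gives (2).

### 3.3 Proof of the Good Edge Lemma

We reduce the lemma to a statement that does not mention weights.

**Definition 3.2 (Ordered System).** An *ordered system* with parameters $(T_0,q,d,\gamma)$, where $T_0\ge2$ is a power of two, consists of:

- a finite set $U$ of *points*;
- a finite indexed family of *lines*, each a sequence of $T_0$ distinct points;
- a finite set of *probes*;
- a nonempty set $\mathcal X$ of probe–line pairs $(P,R)$, each with an integer *index* $i(P,R)\in[1,T_0]$.

A *step* goes from a point to a later point of some line through it. We require three properties.

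- **(O1)** Suppose $(P,R),(P,R')\in\mathcal X$ with $R\ne R'$. If some point of $R$ reaches some point of $R'$ in at most $q$ steps (possibly zero), then $i(P,R)<i(P,R')$.
- **(O2)** For every line $Q$ and every $v\in Q$, we have $\sum_{R\ni v}|R\cap Q|\le2d$. Any two distinct points lie on at most $T_0^{1+\gamma}$ common lines.
- **(O3)** If $(P,R)$ is uniform in $\mathcal X$ and $v$ is uniform on $R$, then
$$\mathbf I(v;P)\le\gamma\log T_0,\qquad \mathbf H(R\mid v)\ge\log d-\gamma\log T_0,\qquad \mathbf H(v)-\mathbf H(R\mid v)\le(2+\gamma)\log T_0.$$

**Theorem 3.2.** *There are absolute constants $\gamma\in(0,1)$ and $C_0$ such that no ordered system with parameters $(T_0,q,d,\gamma)$ satisfies $(2\log|U|)^{C_0}\le q\le T_0^\gamma$.*

*Proof of Lemma 3.1, given Theorem 3.2.* Put $c=\gamma/100$ and $q=\lceil\ell^c\rceil$. By taking $C_1$ large, we make $q$ exceed any desired fixed power of $2\log n/\xi$. Suppose every candidate edge has expected saving less than $\ell/S$. We construct a system forbidden by Theorem 3.2.

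**Heads and tails.** Let $T_0$ be the power of two in $(\ell/(16q^3),\,\ell/(8q^3)]$. The first $\lfloor\ell/3\rfloor+1$ vertices of a path $\pi$ contain at least $q^3/2$ disjoint subpaths with $4T_0$ vertices each. One of them has length at most $4D/q^3$. Every second vertex of this subpath forms the *head* of $\pi$, which has $2T_0$ vertices. Define the *tail* in the same way within the last $\lfloor\ell/3\rfloor+1$ vertices.

Let $e(\pi)$ go from the last vertex of the head to the first vertex of the tail. The subpath of $\pi$ between these vertices has at least $\ell/3$ hops. Condition on the most likely of $2q^2$ intervals of width $D/q^2$ for the length of this subpath. Every candidate edge now has expected saving less than $2q^2\ell/S$.

**Sampling and pruning.** Sample $N=\lfloor S/q^3\rfloor$ independent paths. Discard a sampled path $\pi$ if $e(\pi)$ has saving at least $\ell/4$ on another sampled path. By Markov's inequality and a union bound, this happens with probability at most $8/q$.

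For $k=2,4,8,\dots$, let $p_k(u,v)$ be the probability that $u$ and $v$ are both in the tail, with $v$ between $k$ and $2k-1$ hops after $u$. The edge $(u,v)$ saves at least $k/2$ on such a path. Hence $p_k(u,v)\le4q^2\ell/(Sk)$. Also $\sum_{u,v}p_k(u,v)\le2T_0k$, and therefore $\sum_{u,v}p_k(u,v)^2\le8q^2\ell T_0/S$.

Let $\operatorname{mult}(u,v)$ count the sampled tails containing both $u$ and $v$. Summing over $k$ and the two possible orders, by the triangle inequality in $\ell_2$, gives
$$\mathbb E\sum_{u\ne v}\operatorname{mult}(u,v)^2\le4NT_0^2+N^2(2\log\ell)^2\,\frac{8q^2\ell T_0}{S}\le\frac{33\log^2\ell}{q}\,N\ell T_0.$$

Call $v$ *heavy* in a tail $R$ if $\sum_{u\in R\setminus\{v\}}\operatorname{mult}(u,v)>\ell$. Summing this expression over all tails and all their vertices gives $\sum_{u\neq v}\operatorname{mult}(u,v)^2$. So the expected fraction of tails with more than $T_0$ heavy vertices is at most $33\log^2\ell/q$. The same holds for heads, with multiplicities counted among heads.

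Fix an outcome in which $N'\ge N/2$ paths are not discarded and have at least $T_0$ non-heavy vertices in both head and tail. Keep only these paths. Keep exactly $T_0$ non-heavy vertices in each head and tail, leaving $e(\pi)$ unchanged.

Put $d=\lceil S\ell/n\rceil\ge\ell$. Split vertices into copies so that each copy lies on at most $d$ tails, and do the same separately for heads. Each side has at most $n+NT_0/d\le2n$ copies. Splitting only removes intersections.

**The system.** The lines are the tails, and the probes are the heads. Put $(P,R)\in\mathcal X$ if $P$ meets the head of the path whose tail is $R$. Let $i(P,R)$ be the position on $P$ of one common vertex.

Since $d\geq\ell$ and no kept vertex is heavy, the first part of (O2) holds, both for tails and for heads. Two points lie on at most $\ell$ common lines. We have $T_0\ge\ell^{1-4c}$ and $T_0^\gamma\ge\ell^{90c}$, which gives the rest of (O2) and also $q\le T_0^\gamma$.

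Suppose (O1) fails for the tails $R,R'$ of paths $\pi,\pi'$. Thus $i(P,R')\le i(P,R)$, and some $v\in R$ reaches some $v'\in R'$ in at most $q$ steps. Reroute $\pi'$ as follows:

1. Leave $\pi'$ at position $i(P,R')$ of $P$, and follow $P$ to position $i(P,R)$.
2. Follow $\pi$ to the start of $e(\pi)$, take $e(\pi)$, and follow $\pi$ to $v$.
3. Take the steps from $v$ to $v'$, and rejoin $\pi'$.

Besides $e(\pi)$, the detour has at most $q+3$ pieces. Each has at most $4T_0$ hops and length at most $4D/q^3$. So the detour has at most $\ell/12$ hops, and it replaces at least $\ell/3$ hops. By our conditioning, it adds length $O(D/q^2)\le\xi D/4$. Thus $e(\pi)$ saves at least $\ell/4$ on $\pi'$, and $\pi$ would have been discarded. This proves (O1).

For (O3), sum over ordered pairs of heads to get
$$\sum|P\cap P'|\ge\frac{(N'T_0)^2}{2n},\qquad\sum|P\cap P'|^2\le2dN'T_0.$$
Since $N'T_0=\Omega(nd/q^6)$, Cauchy–Schwarz gives $|\mathcal X|=\Omega(nd^2/q^{18})$. Each line occurs in at most $T_0d$ pairs, so $\mathbf H(R)\ge\log(|\mathcal X|/(T_0d))$. By (O1), the pair $(P,v)$ determines $R$, so $\mathbf H(P,v)=\log(|\mathcal X|T_0)$. Using $\mathbf H(v)\le\log(2n)$ and $\mathbf H(P)\le\log N$, we obtain
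$$\begin{aligned}\mathbf H(R\mid v)&\ge\log d-18\log q-O(1),\\ \mathbf H(v)-\mathbf H(R\mid v)&\le\log(n/d)+18\log q+O(1),\\ \mathbf I(v;P)&\le\log\big(S/(d^2\ell)\big)+18\log q+O(1).\end{aligned}$$
The definition of $S$ gives $n/d\le\ell^{2+c}$ and $S/(d^2\ell)\le\ell^c$. So (O3) holds, contradicting Theorem 3.2. ∎

### 3.4 Proof of Theorem 3.2

Suppose such a system exists. The proof uses a constant $\lambda\le10^{-3}$, chosen sufficiently small after all the other constants introduced below. We then set $\gamma=\lambda/1000$ and take $C_0$ large in terms of $\lambda$. In particular, $q$ and $T_0$ are as large as needed. Constants in $O(\cdot)$ depend on none of these choices.

#### 3.4.1 States and the Potential

For a power of two $T\le T_0$, cut each line into consecutive *segments* of $T$ points. A segment remembers its line, and it inherits the line's pairs in $\mathcal X$ and their indices.

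**Definition 3.3 (State).** A *state* $\mu$ of length $T\ge T_0^{0.05}$ is a distribution on pairs $(P,R)$, where $R$ is a segment of $T$ points paired with $P$ in $\mathcal X$. It also specifies a closed real interval $J_P$ for each probe. We require $i(P,R)\in J_P$ on the support, and
$$|J_P|\ge T_0(T/T_0)^{1.01}.$$
With $v$ uniform on $R$, the *potential* of $\mu$ is
$$\Phi(\mu)=\mathbb E\log\frac{|J_P|}{T}-\mathbf H(R\mid v)+2\,\mathbf I(v;P)+\lambda\big(\mathbf H(v)-\mathbf H(R\mid v)-3.4\log T\big).$$
Let $\Phi^*$ be the infimum of $\Phi$ over all states.

The lower bounds on $T$ and $|J_P|$ imply $|J_P|\ge1$.

**Lemma 3.3.** *The number $\Phi^*$ is finite. Every state with $\Phi(\mu)\le\Phi^*+1$ has length $T\ge T_0^{0.1}$.*

*Proof.* Given $v$, let $Q$ be an independent copy of $R$. Write $\bar R,\bar Q$ for the lines containing $R,Q$. Since $P$ and $Q$ are independent given $v$,
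$$\mathbf H(v\mid P,Q)\ge\log T-\mathbf I(v;P).$$
By (O1), the triple $(P,Q,i(P,R))$ determines $\bar R$, since any two lines meeting $Q$ are at most one step apart. Hence
$$\mathbf H(v\mid P,Q)\le\mathbb E\log(2|J_P|)+\mathbb E\log|\bar R\cap\bar Q|.$$
Applying (I3) conditionally on $(v,Q)$ and using (O2), the last term is at most $\log(2d)-\mathbf H(R\mid v)$.

Next, the cyclic successor of $v$ in $R$ has the same law as $v$. By (O2), revealing it leaves at most $T_0^{1+\gamma}$ choices for $R$. So $\mathbf H(R\mid v)\le\mathbf H(v)+(1+\gamma)\log T_0$. Together, these bounds show that every state satisfies
$$\Phi(\mu)\ge-\log d-2-\lambda(1+\gamma)\log T_0-3.4\lambda\log T.$$
On the other hand, take the uniform distribution on $\mathcal X$ with $J_P=[0,T_0]$. By (O3),
$$\Phi^*\le-\log d+3\gamma\log T_0+\lambda(\gamma-1.4)\log T_0.$$
So a state with $\Phi(\mu)\le\Phi^*+1$ has $3.4\log T\ge(0.397-2\gamma)\log T_0-3/\lambda$. This proves the lemma. ∎

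Let $y(P,R)\in[0,1]$ be the relative position of $i(P,R)$ in $J_P$.

**Definition 3.4 (Clock).** Put $\sigma=q^{-1/2}$. A *clock* for $\mu$ is a family of functions $h_P:U\to[0,1]$ such that:

- $h_P\equiv y(P,R)$ on $R$ whenever $(P,R)$ is in the support;
- $h_P(u)\le h_P(u')+\sigma$ whenever $u$ precedes $u'$ on a line.

Its *variation* is $\mathbb E[h_P(\text{last point of }R')-h_P(\text{first point of }R')]$, where $P$ and $R'$ are drawn independently from their marginals.

Every state has a *canonical clock*, for which the monotonicity error is only $1/q$. Let $\partial(v,u)$ be the least number of steps from $v$ to $u$, and set
$$h_P(u)=\max\Big\{0,\ \max_{(P,R)\in\operatorname{supp}\mu,\ v\in R}\big(y(P,R)-\partial(v,u)/q\big)\Big\}.$$
The first clock property follows from (O1). The second holds because $\partial(v,u')\le\partial(v,u)+1$.

We will pass to new states by conditioning. Let $s$ be a power of two, cut $R$ into $s$ equal *blocks*, and let $B$ be the block containing $v$. Let $Y$ be independent of $v$ given $(P,B)$. Write $\mu_Y$ for the conditional law of $(P,B)$, equipped with new intervals of length $\omega(P,Y)|J_P|$. Since $\mathbf H(B\mid v)=\mathbf H(R\mid v)$, the chain rule gives
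$$\begin{aligned}\mathbb E\,\Phi(\mu_Y)-\Phi(\mu)={}&\mathbb E\log(s\omega)+(1+\lambda)\mathbf I(Y;B\mid v)+2\,\mathbf I(Y;P\mid v)\\&-2\,\mathbf I(Y;P)-\lambda\,\mathbf I(Y;v)+3.4\lambda\log s.\end{aligned}\tag{3}$$

#### 3.4.2 Zooming

Fix a state $\mu$ and a clock whose variation is at most $\Delta\in(0,1]$. Write $h(u)$ for the function $P\mapsto h_P(u)$. For a function $g$ on probes, put $\|g\|=\mathbb E_P|g(P)|$. We use three kinds of labels for a point $u$.

- An *upper label* is a function $g$ with $h(u)\le g\le1$ pointwise, at cost $\|g-h(u)\|/\Delta$. We also allow the symbol $\top$, which has cost 1 and is evaluated as the constant function 1.
- A *lower label* is defined symmetrically, with a symbol $\bot$ evaluated as 0.
- A *rough label* is any function $g$, at cost $\|g-h(u)\|$.

For $s\ge1$, define
$$F^+(s)=\inf\big(\mathbf I(v;g)+s\,\mathbb E[\text{cost}]\big),$$
where the infimum is over finitely valued random upper labels $g$ of $v$. Define $F^-$ and $F^\circ$ in the same way from lower and rough labels. These functions are nonnegative and nondecreasing. Moreover, $F^\pm(s)\le\min\{s,\log|U|\}$, and $F^\circ\le F^+$ when $\Delta=1$.

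For each $s$ and each kind $*\in\{+,-,\circ\}$, fix a labeling rule within 1 of the infimum. Let $E^*(s)$ be $s$ times its expected cost. Testing the same rule at $s/2$ gives
$$E^*(s)\le2\big(F^*(s)-F^*(s/2)+1\big).\tag{4}$$

We now label a block $B$. Choose a uniform point $u^+$ in the next block of $R$, and draw its upper label $g$ from the fixed rule. Set $Z^+=\min\{g+\sigma,1\}$. If $g=\top$ or $B$ is the last block, set $Z^+=\top$. Independently, define $Z^-$ symmetrically from the previous block. Put $Z=(Z^-,Z^+)$.

The following *sandwich property* holds for every probe $P$:

- $Z^+(P)\ge h_P(u)$ for all $u\in R$ up to the end of $B$;
- $Z^-(P)\le h_P(u)$ for all $u\in B$, and for the point of $R$ just before $B$ if there is one.

Put $\omega(P,Z)=Z^+(P)-Z^-(P)+\Delta/s$. The new interval for $P$ is the image of $[Z^-(P),\,Z^-(P)+\omega]$ under the increasing affine map that sends $[0,1]$ onto $J_P$.

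**Lemma 3.4 (Zooming).** *Suppose $2\le s\le q^{1/4}$, $\Delta\ge s^{-0.01}$ and $T/s\ge T_0^{0.05}$. Put*
$$E=E^+(s)+E^-(s),\qquad \Lambda=\log(1+E)+\Big(1-\frac{E+7}{s}\Big)\log\Delta.$$
*Then each $\mu_z$ is a state, and*
$$\mathbb E\log(s\omega)\le\mathbf I(Z;P)+\Lambda+O(1),\tag{5}$$
$$\mathbb E\,\Phi(\mu_Z)+\mathbf I(Z;P)\le\Phi(\mu)+\Lambda+\lambda\big(3.4\log s-\max_\pm F^\pm(s)+E\big)+O(1).\tag{6}$$
*If $\Delta=1$, then also $\mathbb E\|Z^+-Z^-\|\le(E+6)/s$.*

*Proof.* The new intervals contain the required indices by the sandwich property. They are long enough because $\omega\ge s^{-1.01}$.

Put $\tau(u)=\mathbb E_Ph_P(u)$. Unless $B$ is last, the cost of $Z^+$ as a label of $v$ is at most
$$\operatorname{cost}(u^+,g)+\big(\tau(u^+)-\tau(v)+\sigma\big)/\Delta.$$
Restricted to the event that $B$ is not last, the law of $u^+$ is pointwise at most the law of $v$. The differences of $\tau$ telescope over the blocks of $R$, and contribute at most $(\Delta+2\sigma)/s$ in expectation. The last block contributes cost $1/s$. Since $3s\sigma\le\Delta$, we get
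$$s\,\mathbb E\operatorname{cost}(v,Z^+)\le E^+(s)+3.\tag{7}$$
The definition of $F^+$ now gives $\mathbf I(v;Z^+)\ge F^+(s)-E^+(s)-3$.

Let $\nu$ be the output distribution of the fixed rule applied to $v$. The information carried by that rule is at most $F^+(s)-E^+(s)+1$. Compare the law of $g$ given $B$ with the equal mixture of $\nu$ and a point mass at $\top$. Convexity of relative entropy and the domination of the law of $u^+$ give
$$\mathbf I(B;Z^+)\le F^+(s)-E^+(s)+2.$$
Thus $\mathbf I(B;Z^+\mid v)=\mathbf I(B;Z^+)-\mathbf I(v;Z^+)\le5$. The same bounds hold for $Z^-$. The two labels are independent given $B$, and $Z$ depends only on $B$. Hence
$$\mathbf I(Z;P\mid v)\le\mathbf I(Z;B\mid v)\le10,\qquad\mathbf I(Z;v)\ge\max_\pm F^\pm(s)-E-3.\tag{8}$$

Let $\chi$ be $1/s$ plus the costs of $Z^+$ and $Z^-$ as labels of $v$. By (7), $\mathbb E[s\chi]\le E+7$. If neither label is a symbol, then $\mathbb E_P\,\omega(P,Z)=\Delta\chi$. Otherwise $\chi\geq1$, so $\mathbb E_P\,\omega(P,Z)\le2\chi$; this case has probability at most $(E+7)/s$. Now (I1) and Jensen's inequality give (5).

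Substituting (5) and (8) into (3) gives (6). The last assertion follows from (7). ∎

Lemma 3.4 is useful only when $E$ is controlled. The next lemma finds a scale at which it is.

**Lemma 3.5.** *There is an absolute constant $C_2\geq0$ with the following property. Suppose $T\ge T_0^{0.07}$, $s_0$ is a power of two in $[2^{20},q^{1/8}]$, and $\Delta\ge s_0^{-0.01}$. Then*
$$\Phi^*\le\Phi(\mu)+0.9\log\Delta+\lambda\big(3.4\log s_0-0.99\max_\pm F^\pm(s_0)\big)+C_2.$$

*Proof.* Put $F=F^++F^-$ and
$$\Xi(s)=1+F(s)-F(s_0)-10^4\log(s/s_0).$$
Choose a power of two $s_1\ge s_0$ maximizing $\Xi(s)s^{-\lambda}$, and write $\Xi=\Xi(s_1)$. Then
$$1\le(s_1/s_0)^\lambda\le\Xi\le1+2\min\{s_1,\log|U|\}.$$
For large $C_0$, it follows that $s=2s_1$ is at most $q^{1/4}$. So Lemma 3.4 applies at $s$.

Maximality gives $\Xi(s)\le(1+\lambda)\Xi$, that is, $F(s)-F(s_1)\le10^4+\lambda\Xi$. By (4), $E\le20004+2\lambda\Xi$. Consequently,
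$$(E+7)/s\le0.1,\qquad\log(1+E)+\lambda E\le0.004\lambda\Xi+O(1).$$
We also have
$$\begin{aligned}\max_\pm F^\pm(s)&\ge0.99\max_\pm F^\pm(s_0)+0.005F(s_1)\\&\ge0.99\max_\pm F^\pm(s_0)+50\log(s_1/s_0)+0.005(\Xi-1).\end{aligned}$$
Insert these bounds into (6), and use $\Phi(\mu_z)\ge\Phi^*$. The terms in $\Xi$ and $\log(s_1/s_0)$ have negative total coefficients and can be dropped. ∎

#### 3.4.3 Choosing a Scale

From now on, fix a state $\mu$ with $\Phi(\mu)\le\Phi^*+1$. Use its canonical clock and $\Delta=1$. Put $k_1=\lfloor100(C_2+1)/\lambda\rfloor$. Lemmas 3.3 and 3.5, with $s_0=2^{k_1}$, give
$$F^+(2^{k_1}),\ F^-(2^{k_1}),\ F^\circ(2^{k_1})\le3.5k_1.\tag{9}$$

Write $R(t)$ for the $t$-th point of $R$. For any probe $P$ and segment $R$, put
$$f_{P,R}(t)=\max_{t'\le t}h_P(R(t')),\qquad f_{P,R}(0)=f_{P,R}(1).$$
This function is nondecreasing, and it is within $1/q$ of $h_P(R(t))$.

For $t\in\{1,\dots,T\}$, let $L_l(t)=(x,x']$ be the dyadic interval of length $T/2^l$ containing $t$. Define the *slope at level $l$* by
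$$\theta_l(P,R,t)=2^l\big(f_{P,R}(x')-f_{P,R}(x)\big).$$
Under the *product law*, $P$ and $R$ are independent with their marginal distributions, and $t$ is uniform. Under this law, $\theta_l$ is a nonnegative martingale with mean at most 1. Therefore $\mathbb Ee^{-\theta_l}$ is nondecreasing in $l$ and lies in $[0,1]$.

Let $\delta>0$ and an integer $b$ be constants, to be fixed in Section 3.4.5. For small enough $\lambda$, some integer $k\in(b,k_1]$ has all three of the following properties.

- **(K1)** $F^\circ(2^k)-F^\circ(2^{k-b})\le3.7b$.
- **(K2)** $E^+(2^k)$, $E^-(2^k)$, $E^\circ(2^k)$ and $E^\circ(2^{k-b})$ are all $O(1)$.
- **(K3)** $\mathbb Ee^{-\theta_k}-\mathbb Ee^{-\theta_{k-b}}\le\delta$ under the product law.

Indeed, suppose $k_1\ge100b$ and $k_1\ge200b/\delta$. By (9) and telescoping, (K1) fails for less than 96% of the values of $k$. Similarly, (K3) fails for less than 1%. The one-step increment of $F^++F^-+F^\circ$ exceeds 3000 at level $k$ or level $k-b$ for less than 1% of the values. For all other values, (4) gives (K2).

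Apply Lemma 3.4 with $s=2^k$. Since $\lambda k\le100(C_2+1)$, there is a constant $C_3$, independent of $\delta$, $b$ and $\lambda$, such that
$$\mathbf I(Z;P)\le C_3,\qquad\mathbb E[\Phi(\mu_Z)-\Phi^*]\le C_3,\qquad\mathbb E\log(s\omega)\le C_3.\tag{10}$$
Both random variables inside these expectations are nonnegative.

Draw $Z$. Conditionally on $Z$, draw independent copies $(P_j,R_j,t_j)$, for $j=0,1,\dots,m$, of the probe, the segment, and the position of $v$. The constant $m$ is chosen in the next subsection.

#### 3.4.4 The Slope Matrix Has Rank at Least Four

**Lemma 3.6.** *For every $K\ge1$ there is an integer $\kappa=O(K)$ with the following property. For every $m_0$ there is $\epsilon_1>0$ such that the following holds. Let $A\in[0,1]^{m_0\times m_0}$ have zero diagonal, and suppose all its $4\times4$ minors have absolute value less than $\epsilon_1$. Then the indices can be split into $\kappa$ classes so that $A_{jj'}\le2K^{-2}$ whenever $j$ and $j'$ are in the same class.*

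*Proof.* By compactness, it suffices to prove the bound $K^{-2}$ when $A$ has rank at most three.

Among the columns, choose a basis of the column space with maximum volume. By Cramer's rule, $A_{jj'}=\langle x_j,y_{j'}\rangle$ for some $x_j\in[0,1]^3$ and $y_j\in[-1,1]^3$. Use one class for the indices with $x_j=0$, and another for the remaining indices with $y_j=0$. Normalize all other vectors to unit length. Then
$$\langle x_j,y_j\rangle=0,\qquad0\le A_{jj'}\le3\langle x_j,y_{j'}\rangle.$$

Put $\rho=1/(3K)$, and choose a maximal $\rho$-separated subset of the points $(x_j,y_j)\in\mathbb R^6$. To each chosen point associate the unit square
$$\{\alpha x_j-\zeta y_j:\ \alpha,\zeta\in[1,2]\}\subset\mathbb R^3.$$
For all positive coefficients we have $\langle\alpha x_j-\alpha'x_{j'},\,\zeta y_j-\zeta'y_{j'}\rangle\le0$. The squared distance between points of two squares is therefore at least
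$$|\alpha x_j-\alpha'x_{j'}|^2+|\zeta y_j-\zeta'y_{j'}|^2\ge|x_j-x_{j'}|^2+|y_j-y_{j'}|^2\ge\rho^2.$$
So the open $\rho/2$-neighborhoods of the squares are disjoint. Each has volume at least $\rho$ and lies in the ball of radius 4. Hence there are $O(K)$ chosen points.

Assign each index to a chosen point within distance $\rho$. Two indices in the same class satisfy
$$\langle x_j,y_{j'}\rangle+\langle x_{j'},y_j\rangle=-\langle x_j-x_{j'},\,y_j-y_{j'}\rangle\le2\rho^2.$$
Thus $A_{jj'}\le6\rho^2\le K^{-2}$. ∎

We use the following theorem of Goldreich, Goldwasser and Ron [GGR98], in the form given by Alon and Krivelevich [AK02].

> For all $\kappa$ and $\delta_0>0$ there is $m_0$ with the following property. If at least $\delta_0N^2$ edges must be deleted from an $N$-vertex graph to make it $\kappa$-colorable, then at least half of its induced subgraphs on $m_0$ vertices are not $\kappa$-colorable.

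The theorem extends to a graph with a probability distribution on its vertices. Suppose that, under every $\kappa$-coloring, two independent vertices are adjacent and equally colored with probability greater than $\delta_0$. Then $m_0(\kappa,\delta_0)$ independent vertices induce a graph that is not $\kappa$-colorable, with probability at least $1/3$. To see this, replace each vertex by many nonadjacent copies, in proportion to its probability. Some optimal coloring of the resulting graph gives all copies of each vertex the same color, so the theorem applies.

**Lemma 3.7.** *There are constants $m$ and $\epsilon_0>0$, depending only on $C_3$, with the following property. With probability at least $0.996$, the matrix*
$$A=\big(\theta_k(P_j,R_{j'},t_{j'})\big)_{1\le j,j'\le m}$$
*has a $4\times4$ minor of absolute value at least $\epsilon_0$.*

*Proof.* Condition on $Z=z$. Let $(P',R',t')$ be a sample from the conditional law, and define
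$$\alpha(P,R',t')=\frac{\theta_k(P,R',t')}{s\,\omega(P,z)},\qquad\bar\alpha(P,P')=\mathbb E\big[\alpha(P,R',t')\mid P'\big].$$
By the sandwich property, both take values in $[0,1]$. Since $h_{P'}$ is constant on $R'$, we have $\alpha(P',R',t')=0$ and $\bar\alpha(P',P')=0$.

Let $K$ be a large power of two, and take $\kappa$ from Lemma 3.6. Join two probes $P,P'$ if $\max\{\bar\alpha(P,P'),\bar\alpha(P',P)\}>2K^{-2}$. Call $z$ *tame* if, under some $\kappa$-coloring $Y$ of the probes, two independent probes from $\mu_z$ are adjacent and equally colored with probability at most $(100\kappa K)^{-2}$.

**Tame labels are rare.** Suppose $z$ is tame. Let $\mu_{z,Y}$ be $\mu_z$ conditioned on the color of its probe. Since $Y$ is a function of $P$, we have $\mathbf I(Y;P\mid v)\le\mathbf I(Y;P)$. Identity (3), with a single block and unchanged intervals, gives
$$\mathbb E\,\Phi(\mu_{z,Y})\le\Phi(\mu_z)+(1+\lambda)\log\kappa.$$

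Clipping $(h_P-z^-(P))/\omega(P,z)$ to $[0,1]$ gives a clock for these states, because its monotonicity error is at most $s/q\le\sigma$. Consider a color class of probability at least $1/(100\kappa)$. In that class, this clock has variation at most
$$2K^{-2}+K^{-2}+s/q\le4K^{-2}.$$
Apply Lemma 3.5 with $\Delta=4K^{-2}$ and $s_0=K^{200}$, taking $\lambda$ small enough that $\lambda\log s_0\le1$. It shows that the class has potential at least $\Phi^*+1.8\log K-O(1)$.

Such classes have total probability at least $0.99$. All other classes have potential at least $\Phi^*$. Therefore
$$\Phi(\mu_z)\ge\Phi^*+0.7\log K-O(1).$$
By (10) and Markov's inequality, we can fix $K$ so that $Z$ is tame with probability at most $0.002$.

**The other labels give a large minor.** Suppose $z$ is not tame. Apply the colorability theorem and then Lemma 3.6. With probability at least $1/3$, the matrix $\bar\alpha(P_j,P_{j'})$ on $m_0$ samples has a $4\times4$ minor of absolute value at least $\epsilon_1$.

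Given the probes, the columns of the matrix $\alpha(P_j,R_{j'},t_{j'})$ are independent. Their means are the columns of $\bar\alpha(P_j,P_{j'})$. By multilinearity, the corresponding minor has expectation at least $\epsilon_1$ in absolute value. This minor is bounded by 24. So its absolute value is at least $\epsilon_0=\epsilon_1/2$ with probability at least $\epsilon_1/48$.

Take $m$ to be a large enough multiple of $m_0$ that one of the independent groups succeeds with probability at least $0.998$. Finally, passing from $\alpha$ to $A$ multiplies each row by $s\omega\ge1$. ∎

#### 3.4.5 Final Bound

We show that Lemma 3.7 contradicts (K1). Fix constants in the following order.

- Put $a=1000$.
- By (10), choose $M\geq1$ so that $s\,\omega(P_j,Z)\le M$ for all $1\le j\le m$ with probability at least $0.998$. On this event, the entries of $A$ lie in $[0,M]$.
- Let $\mathcal A$ be the compact set of $4\times4$ matrices with entries in $[0,M]$ and determinant at least $\epsilon_0$ in absolute value. Let $M'\ge1$ bound the $\ell_\infty$ operator norms of their inverses.
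- Put $\eta=2^{-a}/(5M')$, and choose an integer $a'$ with $2^{a'}\ge M/\eta$.

**Clocks are nearly linear.** Let $k-b\le l\le k-a'$. Call $(P,R,t)$ *$l$-irregular* if $\theta_k\le M$ and at least one of the following holds:

- $|\theta_l-\theta_k|>\eta$;
- one of the $2^{a'}$ subintervals of $L_l(t)$ at level $l+a'$ has slope differing from $\theta_l$ by more than $\eta$.

Under the product law, the martingale property and (K3) give, for $k-b\le l\le l'\le k$,
$$\mathbb E\big[e^{-\theta_{l'}}-e^{-\theta_l}+e^{-\theta_l}(\theta_{l'}-\theta_l)\big]\le\delta.$$
The integrand is nonnegative. It is at least $e^{-M-2}\eta^2/2$ when the two slopes differ by more than $\eta$ and one of them is at most $M+1$. So the probability of being $l$-irregular under the product law is at most $2(1+2^{a'})e^{M+2}\delta/\eta^2$.

For $j\ne j'$, conditional independence gives $\mathbf I(P_j;R_{j'},t_{j'})\le\mathbf I(P;Z)\le C_3$. For $j=j'$, all slopes vanish. By (I2), we can now fix $\delta$ so that, for each $l$, some triple $(P_j,R_{j'},t_{j'})$ with $1\le j,j'\le m$ is $l$-irregular with probability at most $0.002$.

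Below, $O^*(1)$ may depend on the constants fixed so far, but not on $b$ or $\lambda$.

**Coordinates.** Fix a finite entrywise $\eta$-net of $\mathcal A$, contained in $\mathcal A$. Define a *type* $\Theta$ as follows. If the large minor of Lemma 3.7 exists and $s\,\omega(P_j,Z)\le M$ for all $1\le j\le m$, then $\Theta$ records the rows and columns of one such minor, together with a net matrix $\hat A$ approximating that submatrix. Otherwise $\Theta$ records failure. Thus $\mathbf H(\Theta)=O^*(1)$.

Let $v=R_0(t_0)$, and define
$$X=\hat A^{-1}\big(h_{P_j}(v)\big)_{j\text{ a recorded row}}\in\mathbb R^4.$$
On failure put $X=0$. Write $X_l=\lfloor2^lX\rfloor$, taken coordinatewise.

Draw rough labels $g$ and $g'$ of $v$ from the fixed rules at scales $2^k$ and $2^{k-b}$, respectively, using fresh independent randomness. Put
$$\mathcal C=(P_1,\dots,P_m,\Theta,g').$$
We will bound $\mathbf H(X_k\mid\mathcal C)$ from both sides.

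Both bounds use the following observation. Suppose $V$ is independent of $g'$ given $v$. Suppose also that from $V$ we can sample a point $v'$ with the same law as $v$. Then
$$\mathbf I(v;g'\mid V)\le1+2^{k-b}\,\mathbb E\|h(v)-h(v')\|.\tag{11}$$
Indeed, the left side equals $\mathbf I(v;g')-\mathbf I(V;g')$, which is at most $\mathbf I(v;g')-\mathbf I(v';g')$. Now regard $g'$ as a rough label of $v'$, and use the triangle inequality and the near-optimality of its rule.

**Claim 3.8.** $\mathbf H(X_k\mid\mathcal C)\le3.7b+O^*(1)$.

*Proof.* For $j\ge1$ we have $\mathbf I(P_j;v,g)\le C_3$. By (I1) and (K2),
$$\mathbb E\log\big(1+2^k|h_{P_j}(v)-g(P_j)|\big)=O(1).$$
So $(g,\mathcal C)$ predicts $X_k$ up to an integer error whose logarithmic moment is $O^*(1)$. By (I3), $\mathbf H(X_k\mid g,\mathcal C)=O^*(1)$.

Given $v$, the label $g$ is independent of all the other variables. Hence
$$\mathbf I(X_k;g\mid\mathcal C)\le\mathbf I(v;g\mid g')=\mathbf I(v;g)-\mathbf I(v;g')+\mathbf I(v;g'\mid g).$$
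By (K1) and (K2), the difference of the first two terms on the right is at most $3.7b+O(1)$. For the last term, apply (11) with $V=g$, resampling $v'$ from the law of $v$ given $g$. By (K2), this term is $O(1)$. ∎

**Claim 3.9.** $\mathbf H(X_k\mid\mathcal C)\ge3.92b-O^*(1)$.

*Proof.* Put $l_0=k-b$. We first show that $\mathcal C$ reveals little about the position along any sampled segment:
$$\mathbf I\big(t_j;\mathcal C\mid R_j,L_{l_0}(t_j)\big)=O^*(1)\qquad(1\le j\le m).\tag{12}$$
Reveal the parts of $\mathcal C$ in the following order.

1. The probe $P_j$ contributes nothing, since $t_j$ is independent of $(P_j,R_j)$.
2. For $g'$, apply (11) with $V=(P_j,R_j,L_{l_0}(t_j))$, and with $v'$ uniform in the corresponding part of $R_j$. The sandwich property gives $\mathbb E\|h(v)-h(R_j(t_j))\|\le\mathbb E\|Z^+-Z^-\|=O(2^{-k})$. Also $\mathbb E\|h(R_j(t_j))-h(v')\|\le2^{-l_0}+1/q$. So $g'$ contributes $O(1)$.
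3. The other probes are independent of everything revealed so far, and of $t_j$, given $Z$. They contribute at most $mC_3$.
4. The type contributes at most $\mathbf H(\Theta)$.

This proves (12).

Now fix $r\in\{1,2,3,4\}$ and $l\in[l_0,k-a']$. Let $(R,t)$ be the sample in the $r$-th recorded column, or sample 1 on failure. Write $L_l=L_l(t)$. Let $\mathcal G$ be the event that $\Theta$ is not failure and no triple is $l$-irregular. Then $\Pr[\mathcal G]\ge0.99$.

On $\mathcal G$, let $j$ be a recorded row, let $\hat A_{jr}$ be the corresponding entry of $\hat A$, and let $x$ be the left endpoint of $L_l$. Then
$$\big|h_{P_j}(v)-f_{P_j,R}(x)-\hat A_{jr}(t-x)/T\big|\le5\eta2^{-l}.$$
In units of $\eta2^{-l}$, the error has four parts:

- two units for approximating the slopes at level $l+a'$ by $\theta_k$;
- one for interpolating between grid points at that level, by monotonicity;
- one for replacing $\theta_k$ by $\hat A_{jr}$;
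- one for $|h_{P_j}(v)-f_{P_j,R}(t)|\le M2^{-k}$, by the sandwich property.

Multiplying by $\hat A^{-1}$ gives
$$\big\|X-x_0-(t/T)\,\mathbf e_r\big\|_\infty\le2^{-l-a},$$
where $\mathbf e_r$ is the $r$-th unit vector and $x_0$ is determined by $(\mathcal C,R,L_l)$.

Use superscripts for coordinates. Given $(\mathcal C,R,L_l)$ and $\mathcal G$, the pair $(X^{\ne r}_{l+a},X^r_l)$ has at most $3^4$ values. Given also $X^r_{l+a}$, the interval $L_{l+a}$ has at most 4 values. Revealing whether $\mathcal G$ holds costs one bit. When it fails, $L_{l+a}$ still has only $2^a$ values. Since $1+\log324<10$, we conclude that
$$\mathbf H\big(X^r_{l+a}\mid X^{\ne r}_{l+a},X^r_l,\mathcal C\big)\ge\mathbf H(L_{l+a}\mid R,L_l,\mathcal C)-0.01a-10.\tag{13}$$

By the chain rule, the sum over $r$ of the left side of (13) is at most $\mathbf H(X_{l+a}\mid X_l,\mathcal C)$. Put $l_1=l_0+a\lfloor(b-a')/a\rfloor$, and sum (13) over $r$ and over $l=l_0,l_0+a,\dots,l_1-a$. Both sides telescope. Since $a=1000$,
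$$\mathbf H(X_k\mid\mathcal C)\ge\sum_{r=1}^4\mathbf H(L_{l_1}\mid R,L_{l_0},\mathcal C)-0.08(l_1-l_0),$$
where $(R,t)$ depends on $r$ as above.

For each fixed sample $j$, (12) says that the corresponding conditional entropy is within $O^*(1)$ of its maximum value $l_1-l_0$. The recorded sample is determined by $\mathcal C$. Its deficit is therefore at most the sum of these $m$ deficits. Hence the right side is at least $3.92(l_1-l_0)-O^*(1)$, and $l_1-l_0=b-O^*(1)$. ∎

Choose $b$ large enough that Claims 3.8 and 3.9 contradict each other. Then choose $\lambda$, $\gamma$ and $C_0$ as described at the start of Section 3.4. This proves Theorem 3.2, and with it Lemma 3.1 and the bound (2). ∎

### 3.5 The $\beta>n^{1/(3+c)}$ Regime

We use the sampling reduction of [KP22a], with a deterministic hitting set. Put $\beta'=\lceil(n/\beta)^{1/(2+c)}\rceil$. The upper limit on $\beta$ ensures $\beta'\ge(\log n/\varepsilon)^{C/3}$. If $\beta<6\beta'$, then $\beta=\Theta(n^{1/(3+c)})$, and (2) already suffices.

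Otherwise put $h=\lfloor\beta/(3\beta')\rfloor$, and fix one shortest path for each reachable pair. Greedily choose a set $V'$ of $n'=O((n/h)\log n)$ vertices that meets every $h$-vertex subpath of these paths. Form a graph on $V'$ with an edge of weight $\operatorname{dist}_G(u,u')$ whenever some shortest $uu'$-path has at most $h$ hops. This graph preserves distances within $V'$, and its weights are at most $nW$.

Apply (2) to this graph with hopbound $\beta'$. The result is a hopset of $G$ with hopbound $2h+\beta'h\le\beta$. Since $n'=O(\beta'(n/\beta)\log n)$, we have
$$n'+\frac{n'^2}{\beta'^{\,3+c}}=O\Big((n/\beta)^{\frac{3+c}{2+c}}\log^2n\Big).$$
This completes the proof of Theorem 1.1. ∎

## A Implications for Distance Preservers

Given $p$ demand pairs, a *$(1+\varepsilon)$-approximate distance preserver* is a subgraph that preserves their distances up to a factor $1+\varepsilon$. The hopsets of [BW23] give size $\tilde O(np^{1/3}+n^{2/3}p^{2/3})$. According to [BDH+26], this is the best known bound for $p\ge n^{3/4}$.

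**Theorem A.1.** *For fixed $\varepsilon\in(0,1)$ and polynomially bounded positive integer weights, every directed graph has such a preserver with*
$$\tilde O\big(np^{1/(3+c)}+p\,(n^2/p)^{1/(3+c)}\big)$$
*edges.*

*Proof.* We apply the reduction of Kogan and Parter [KP22b]. Put
$$N(\beta)=\max\big\{n^2/\beta^{3+c},\ (n/\beta)^{(3+c)/(2+c)}\big\},\qquad\beta_j=\lceil n/2^j\rceil.$$
Let $H_0=\emptyset$. For $j\geq1$, let $H_j$ be a $(\beta_j,\varepsilon/(4\log n))$-hopset of size $\tilde O(N(\beta_j))$. Let $J$ be the first index with $N(\beta_J)\ge p$.

Route each demand in $G\cup H_J$ with at most $\beta_J$ hops. For each $1\le j\le J$, route each edge of $H_j$ in $G\cup H_{j-1}$ with at most $\beta_{j-1}$ hops. Keep the edges of $G$ used by these routes.

The stretch is at most $(1+\varepsilon/(4\log n))^{J+1}\le1+\varepsilon$. Since $\beta N(\beta)$ is decreasing and $N(\beta_J)=O(p)$, the number of kept edges is at most
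$$p\beta_J+\sum_j|H_j|\beta_{j-1}=\tilde O(p\beta_J).$$
Solving $N(\beta_J)\ge p$ for $\beta_J$ gives the stated bound. ∎

## B Exact Hopsets in Unweighted Graphs

*Proof of Theorem 1.2.* We treat an undirected graph as a symmetric directed graph, and we may assume that $n$ is large. Put $L=\lceil\sqrt n\rceil$ and $\beta=\lceil n^{3/(6+2c)}\rceil$.

Choose $O(\sqrt n\log n)$ vertices that meet every $L$-vertex subpath of a fixed family of shortest paths, one for each reachable pair. Join all reachable pairs of chosen vertices, using $O(n\log^2n)$ edges. It now suffices to give every pair at distance at most $L$ a shortest path with at most $\beta$ hops. The final hopbound is then $2\beta+1$.

Run the phases of Section 3.1 on these pairs, always taking $\pi_{st}$ to be a shortest path in $G\cup H$ with the fewest hops. We show that in phase $\ell\ge\beta$ some edge saves $\Omega(\ell/n)$ hops per active path on average, without increasing any length.

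Form a graph $\hat G$ on the $2nL$ vertices $(u,j)$ with $0\le j<2L$. For each edge $(u,u')$ of weight $w$ in $G\cup H$, include all edges $(u,j)\to(u',j+w)$, with weight $w$. Lift a uniformly random active path to $\hat G$, with a uniformly random integer starting time in $[0,L)$.

Apply Lemma 3.1 with $D=L$ and $\xi=1/2$. Since $\ell^{3+c}\ge n^{3/2}$, its parameter $S$ is $O(nL)$. So some candidate edge $\hat e:(x,j)\to(y,j')$ has expected saving $\Omega(\ell/(nL))$.

All paths between two given vertices of $\hat G+\hat e$ have the same length. Every rerouted path therefore projects to a shortest path. If its saving is positive, it must use $\hat e$, because $\pi_{st}$ had the fewest hops. This forces the starting time to be $j-\operatorname{dist}(s,x)$.

Thus each active path benefits for at most one of its $L$ starting times. It follows that the edge $(x,y)$ saves $\Omega(\ell/n)$ hops on average in $G\cup H$. As in Section 3.2, each phase adds $O(n\log n)$ edges, and there are $O(\log n)$ phases. ∎
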